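# The gap edges of the Hofstadter butterfly are differentiable at every irrational flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every edge of the spectrum of the almost Mathieu operator is a differentiable function of the frequency at every irrational frequency, for every nonzero coupling. So the boundary curves of the Hofstadter butterfly, which have corners at the rationals, have a tangent everywhere else. For an arbitrary $C^4$ potential we prove that both one-sided derivatives exist at every irrational frequency. We also show that at critical coupling each energy in the spectrum carries exactly one eigenstate.

## 1. Introduction

We study how the spectrum of the Schrödinger operator

$$(H_{\alpha,x}\psi)_j=\psi_{j+1}+\psi_{j-1}+V(x+j\alpha)\psi_j \tag{1.1}$$

on $\ell^2(\mathbb Z)$ depends on the frequency $\alpha$. The potential $V$ is a real function on $\mathbb T=\mathbb R/\mathbb Z$, and $\Sigma_\alpha$ denotes the union over $x$ of the spectra of $H_{\alpha,x}$. The solutions of $H_{\alpha,x}\psi=E\psi$ are the orbits of a skew product:

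$$\vec\psi_{j+1}=A(x+j\alpha)\vec\psi_j,\qquad \vec\psi_j=\begin{pmatrix}\psi_j\\ \psi_{j-1}\end{pmatrix},\qquad A(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix}. \tag{1.2}$$

The main example is the almost Mathieu (AM) potential $V(x)=2\lambda\cos(2\pi x)$. At the critical coupling $\lambda=1$ it describes an electron on the square lattice with magnetic flux $\alpha$ per cell [1]. The plot of $\Sigma_\alpha$ against $\alpha$ is then the Hofstadter butterfly [3].

The set $\Sigma_\alpha$ depends continuously on $\alpha$ [4,10]. So every finite endpoint of a component of $\mathbb R\setminus\Sigma_{\alpha_0}$ extends to a continuous function $E(\alpha)$ near $\alpha_0$. We call this function an *edge* at $\alpha_0$. It is a *lower* edge if the gap lies below it, and an *upper* edge otherwise. The bottom and the top of the spectrum are included.

Bellissard proved that edges are Lipschitz continuous [13]; extensions can be found in [14,15]. At a rational flux, an AM edge has two different one-sided derivatives. They are given by the Wilkinson–Rammal formula [5,12], which was established rigorously in [11]. So these curves have a dense set of corners. The Lipschitz bound gives a tangent at almost every $\alpha$, but says nothing about any given irrational value.

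The same question is left open by renormalization. Koch [19] found a period-three orbit of the renormalization transformation for the inverse golden mean $\alpha_*$. He gave numerical evidence that it governs the butterfly near the top of $\Sigma_{\alpha_*}$; see also [17,20]. As he points out, that analysis keeps $\alpha$ fixed, so it does not see the flux direction.

Our main result describes this direction at every edge and every irrational flux.

**Theorem 1.1.** *Let $V(x)=2\lambda\cos(2\pi x)$ with $\lambda\ne0$, and let $\alpha_0$ be irrational. Then every edge $E$ at $\alpha_0$ is differentiable at $\alpha_0$. More precisely,*

$$\frac{E(\alpha')-E(\alpha)}{\alpha'-\alpha}\longrightarrow E'(\alpha_0)\qquad\text{as }\alpha,\alpha'\to\alpha_0,\quad \alpha\neq\alpha'. \tag{1.3}$$

*In particular, $E'$ is continuous on the irrationals in the domain of $E$.*

No arithmetic condition is imposed. As far as we know, at critical coupling this was not known for any specific irrational, the golden mean included. For other potentials we prove the following.

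**Theorem 1.2.** *Let $V\in C^4(\mathbb T)$, and let $\alpha_0$ be irrational. Then every edge at $\alpha_0$ has a left and a right derivative at $\alpha_0$. For a lower edge, the right derivative is at most the left derivative. For an upper edge, it is at least the left derivative.*

Any corner at an irrational frequency therefore bends the opposite way from the corners at the rationals.

The last result concerns all energies in the spectrum. Let $\mathcal A_\alpha$ be the rotation algebra, the universal $C^*$-algebra generated by unitaries $W_m$, $m\in\mathbb Z^2$, with

$$W_mW_n=e^{i\pi\alpha(m_1n_2-m_2n_1)}W_{m+n}. \tag{1.4}$$

Put $U=W_{(1,0)}$ and $Z=W_{(0,1)}$. We identify a function on $\mathbb T$ with the corresponding function of $Z=e^{2\pi ix}$, so that $UfU^*=f(\cdot+\alpha)$. The operators (1.1) are representations of $H=U+U^*+V\in\mathcal A_\alpha$, whose spectrum is $\Sigma_\alpha$.

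An *eigenstate* for $E$ is a state $\omega$ on $\mathcal A_\alpha$ with $\omega((H-E)^2)=0$. Every $E\in\Sigma_\alpha$ has one. Eigenstates record the limiting local statistics of approximate eigenfunctions.

**Theorem 1.3.** *Let $V(x)=2\cos(2\pi x)$, and let $\alpha$ be irrational. Then every $E\in\Sigma_\alpha$ has exactly one eigenstate $\omega_E$. For every $a\in\mathcal A_\alpha$, the function $\bar a(E)=\omega_E(a)$ is continuous on $\Sigma_\alpha$, and*

$$\lim_{T\to\infty}\Big\|\frac1T\int_0^Te^{itH}a\,e^{-itH}dt-\bar a(H)\Big\|=0. \tag{1.5}$$

At a rational flux, the Wilkinson–Rammal formula gives the one-sided derivatives of a lower edge as $M\pm2\pi\sqrt{D_1D_2}$. Here $M$ is an orbital magnetic moment, and $D_1,D_2$ are inverse effective masses, or Drude weights [2]. In Section 3 we show that one inequality in this formula holds at every flux, uniformly enough to be applied in both directions between two nearby fluxes. The theorems are reduced in Section 4 to two facts about irrational flux: the product $D_1D_2$ vanishes, and the AM eigenstate at an edge is unique. These are proved in Sections 5 and 6.

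Several ingredients come from earlier work. Representing a change of flux by a harmonic oscillator follows [12,13]. The use of resolvents as approximate correctors follows [7]. Eigenstates of the AM operator, and the difference equations in Section 6, were studied by Riedel [9], and the noncritical uniqueness statement is close to his results. The last step of Section 6 uses the chiral gauge; see [16].

## 2. Some consequences and observations

Nothing in this section is used in the proofs.

The derivative in Theorem 1.1 is given by

$$E'(\alpha_0)=-2\pi\lim_{z\to E}\operatorname{Im}\omega\big(v_1(H-z)^{-1}v_2\big),\qquad v_1=i(U-U^*),\quad v_2=i\lambda(Z-Z^*), \tag{2.1}$$

where $\omega$ is the unique eigenstate at the edge, and $z$ approaches $E$ from within the gap. The proof also shows that the edge is differentiable jointly in $\alpha$ and in every sufficiently smooth perturbation of $H$. In particular, each edge is differentiable in $\lambda$ at the transition point $\lambda=1$. By (1.3), the corners at rationals $p/q$ shrink to zero as $p/q\to\alpha_0$.

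Consider now the top edge at $\alpha_*$, with $\lambda=1$. In Koch's picture [19], three renormalization steps magnify the flux direction by $\alpha_*^{-6}=17.94\ldots$ and, numerically, the energy direction by $\mu_1=30.79\ldots$. Theorem 1.1 implies that, for $0<\mu\le\alpha_*^{-6}$ and fixed $\delta$,

$$\mu^n\big[E(\alpha_*+\alpha_*^{6n}\delta)-E(\alpha_*)-E'(\alpha_*)\alpha_*^{6n}\delta\big]\to0 .$$

So a nonlinear scaling limit of this edge requires an energy factor larger than $\alpha_*^{-6}$, in agreement with the value of $\mu_1$. With such a factor, the tangent line has to be subtracted before magnifying, unless it happens to be horizontal. Our method gives no rate in (1.3), and it does not determine $\mu_1$.

Theorem 1.3 shows that the only elements of $\mathcal A_\alpha$ commuting with the critical $H$ are the functions of $H$. The symmetry $W_m\mapsto W_{-m}$ gives $\omega_E(v_1)=0$ for all $E$. So if $J$ is the position operator on $\ell^2(\mathbb Z)$, then

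$$\sup_x\|e^{itH_{\alpha,x}}Je^{-itH_{\alpha,x}}-J\|=o(t)$$

for every irrational $\alpha$.

## 3. The variational problem

In this section $\alpha$ may be rational, and $H$ need not be a Schrödinger operator. Inner products are linear in the second argument.

### 3.1. Edges and eigenstates

Let $\mathcal W$ be the real Banach space of families $h=(h_m)_{m\in\mathbb Z^2}$ with $h_{-m}=\bar h_m$ and

$$\|h\|=\sum_m(1+|m|)^3|h_m|<\infty .$$

Put $H=\sum h_mW_m\in\mathcal A_\alpha$. The case $H=U+U^*+V$ with $V\in C^4$ is included. The spectrum $\Sigma(\alpha,h)$ of $H$ is continuous in $(\alpha,h)$ for the Hausdorff distance [4,13].

Fix a lower edge $E_0$ of $\Sigma(\alpha_0,h_0)$, and choose $g>0$ such that $(E_0-3g,E_0)$ is free of spectrum. We only consider parameters near $(\alpha_0,h_0)$, and we write $E=E(\alpha,h)$ for the continuation of $E_0$. Then $K=H-E$ has no spectrum in $(-2g,0)$. With $R_\eta=(K+\eta)^{-1}$ and $0<\eta\le g$, this gives

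$$|K|\le K+K^2/g,\qquad R_\eta\ge-1/g,\qquad \|R_\eta\|\le1/\eta. \tag{3.1}$$

If $\omega$ is an eigenstate for $E$, then its GNS vector $\Omega$ satisfies $K\Omega=0$. For $k\in\mathcal W$ we write $\omega(k)=\sum k_m\omega(W_m)$.

Suppose $(\alpha_n,h_n)\to(\alpha_0,h_0)$, and let $\omega_n$ be eigenstates for $E(\alpha_n,h_n)$. We write $\omega_n\to\omega$ if $\omega_n(W_m)\to\omega(W_m)$ for every $m$. Since $|\omega_n(W_m)|\le1$, convergent subsequences exist. Positivity and the eigenstate condition pass to the limit, so every limit is an eigenstate for $E_0$.

### 3.2. A second order estimate

Let $(\alpha',h')$ be a second parameter, with edge $\tilde E$. Let $H'$ be a self-adjoint operator with spectrum in $\Sigma(\alpha',h')$, and put $T=H'-E$. The point of $\Sigma(\alpha',h')$ closest to $E-g$ is $\tilde E$. Hence, for every vector $\Psi$,

$$\|(T+g)\Psi\|^2\ge(\tilde E-E+g)^2\|\Psi\|^2\ge\big(g^2+2g(\tilde E-E)\big)\|\Psi\|^2 .$$

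That is,

$$(\tilde E-E)\|\Psi\|^2\le\langle\Psi,T\Psi\rangle+\tfrac1{2g}\|T\Psi\|^2. \tag{3.2}$$

We apply this with $\Psi=\Phi-\varepsilon R_\eta a\Phi$, where $\Phi$ is a unit vector with $K\Phi=0$. Assume that $T=K+\varepsilon a+\varepsilon^2b+O(\varepsilon^3)$ on the vectors $\Phi$ and $R_\eta a\Phi$, with $a,b$ symmetric. Since $KR_\eta=1-\eta R_\eta$, we have

$$T\Psi=\varepsilon\eta R_\eta a\Phi+O(\varepsilon^2),$$

$$\langle\Psi,T\Psi\rangle=\varepsilon\langle\Phi,a\Phi\rangle+\varepsilon^2\big[\langle\Phi,b\Phi\rangle-\langle a\Phi,R_\eta a\Phi\rangle-\eta\|R_\eta a\Phi\|^2\big]+O(\varepsilon^3).$$

As $\eta^2/(2g)\le\eta$, the right hand side of (3.2) is at most

$$\varepsilon\langle\Phi,a\Phi\rangle+\varepsilon^2\big[\langle\Phi,b\Phi\rangle-\langle a\Phi,R_\eta a\Phi\rangle\big]+O(\varepsilon^3). \tag{3.3}$$

The error term may depend on $\eta$.

**Lemma 3.1.** *Suppose that $H_\varepsilon=H+\varepsilon a+\varepsilon^2b+O(\varepsilon^3)\in\mathcal A_\alpha$ is self-adjoint and has the same spectrum as $H$ for all small real $\varepsilon$. Let $\omega$ be an eigenstate for $E$. Then:*

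1. *$\omega(a)=0$;*
2. *$\omega(b)-\omega(aR_\eta a)$ decreases to a nonnegative limit as $\eta\downarrow0$;*
3. *$a\Omega=|K|^{1/2}\xi$ for some $\xi\perp\ker K$.*

**Proof.** Take $\Phi=\Omega$. Since $\tilde E=E$, the expression (3.3) is nonnegative for both signs of $\varepsilon$. So $\omega(a)=0$ and $\omega(aR_\eta a)\le\omega(b)$.

If $\nu$ is the spectral measure of $K$ for $a\Omega$, then $\omega(aR_\eta a)=\int(t+\eta)^{-1}d\nu(t)$. This increases as $\eta\downarrow0$, and it stays bounded. Since $\nu$ vanishes on $(-2g,0)$, monotone convergence gives $\nu(\{0\})=0$ and $\int|t|^{-1}d\nu<\infty$. ∎

Define $\partial_jW_m=im_jW_m$ and $v_j=\partial_jH$ for $j=1,2$. The maps $W_m\mapsto e^{i\varepsilon m_j}W_m$ are automorphisms, so Lemma 3.1 applies with $a=v_j$ and $b=\frac12\partial_j^2H$. In particular $\omega(v_j)=0$. Put

$$D_j^\eta(\omega)=\tfrac12\omega(\partial_j^2H)-\omega(v_jR_\eta v_j),\qquad M^\eta(\omega)=-2\pi\operatorname{Im}\omega(v_1R_\eta v_2). \tag{3.4}$$

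By Lemma 3.1 and dominated convergence, these have finite limits $D_j(\omega)\ge0$ and $M(\omega)$ as $\eta\downarrow0$. The limits are affine functions of $\omega$.

### 3.3. Changing the flux

**Proposition 3.2.** *Let $(\alpha_n,h_n)$ and $(\alpha_n',h_n')$ both converge to $(\alpha_0,h_0)$. Put $\delta_n=\alpha'_n-\alpha_n$ and $k_n=h'_n-h_n$. Let $\omega_n$ be eigenstates for $E(\alpha_n,h_n)$, with $\omega_n\to\omega$. Then*

$$E(\alpha'_n,h'_n)-E(\alpha_n,h_n)\le M(\omega)\delta_n+\omega(k_n)+2\pi\sqrt{D_1(\omega)D_2(\omega)}\,|\delta_n|+o(|\delta_n|+\|k_n\|). \tag{3.5}$$

**Proof.** Fix $\eta\in(0,g]$ and $s>0$. Write $\delta_n=\sigma\varepsilon^2/(2\pi)$ with $\sigma=\pm1$ and $\varepsilon\ge0$. On $L^2(\mathbb R)$, let $X_1=-i\sigma\,d/dt$ and $X_2=t$, so that $[X_1,X_2]=-i\sigma$. If $\mathcal H_n$ is the GNS space of $\omega_n$, then

$$W'_m=W_m\otimes e^{i\varepsilon(m_1X_1+m_2X_2)}$$

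satisfies (1.4) with flux $\alpha'_n$ on $\mathcal H_n\otimes L^2(\mathbb R)$.

Let $\varphi$ be the real centered Gaussian of norm one with

$$\langle\varphi,X_1^2\varphi\rangle=\frac s2,\qquad\langle\varphi,X_2^2\varphi\rangle=\frac1{2s},\qquad\langle\varphi,X_1X_2\varphi\rangle=-\frac{i\sigma}2 .$$

Take $\Phi=\Omega_n\otimes\varphi$, and assume first that $k_n=0$. Taylor's formula and the definition of the norm of $\mathcal W$ give the expansion required in Section 3.2, uniformly in $n$, with

$$a=\sum_jv_j\otimes X_j,\qquad b=\tfrac12\sum_{j,l}\partial_j\partial_lH\otimes X_jX_l .$$

We have $\langle\Phi,a\Phi\rangle=0$. Inserting the moments of $\varphi$, the second term in (3.3) becomes

$$\pi|\delta_n|\big(sD_1^\eta(\omega_n)+s^{-1}D_2^\eta(\omega_n)\big)+\delta_nM^\eta(\omega_n). \tag{3.6}$$

For general $k_n$, the operator $T$ has the additional term $\sum_m(k_n)_mW'_m$. This adds $\omega_n(k_n)+O(\varepsilon\|k_n\|+\|k_n\|^2)$ to the right hand side of (3.2). Since $\|\Psi\|^2=1+O(\varepsilon)$, the left hand side of (3.5) is at most (3.6) plus $\omega_n(k_n)+o(|\delta_n|+\|k_n\|)$.

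For fixed $\eta$, the function $(t+\eta)^{-1}$ is a uniform limit of polynomials on a fixed compact set containing the spectra of all the operators $K$. Hence $D_j^\eta(\omega_n)\to D_j^\eta(\omega)$ and $M^\eta(\omega_n)\to M^\eta(\omega)$. The weight in the norm of $\mathcal W$ gives $\omega_n(k_n)-\omega(k_n)=o(\|k_n\|)$. Now let $n\to\infty$, then $\eta\downarrow0$, and take the infimum over $s$. ∎

Two more facts are needed. They are proved in Sections 5 and 6.

**Lemma 3.3.** *Let $\alpha$ be irrational, $V\in C^4$, and let $E$ be a lower edge for $H=U+U^*+V$. Then either $D_1(\omega)=0$ for all eigenstates $\omega$ for $E$, or $D_2(\omega)=0$ for all of them.*

**Lemma 3.4.** *Let $\alpha$ be irrational and $V(x)=2\lambda\cos(2\pi x)$ with $\lambda\neq0$. Then every lower edge has a unique eigenstate. If $\lambda=1$, the same is true for every $E\in\Sigma_\alpha$.*

## 4. Proof of Theorems 1.1, 1.2, and 1.3

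Assume Lemmas 3.3 and 3.4. The automorphism $U\mapsto-U$, $Z\mapsto Z$ shows that replacing $V$ by $-V$ reflects the spectrum. So it suffices to treat lower edges. By Lemma 3.3, the square root in (3.5) vanishes.

**Proof of Theorem 1.1.** Let $\omega$ be the unique eigenstate for $E_0$. By compactness, any sequence of eigenstates for $E(\alpha_n,h_n)$ converges to $\omega$ when $(\alpha_n,h_n)\to(\alpha_0,h_0)$. So Proposition 3.2 applies to any two parameter sequences, and also with their roles exchanged. Together, the two inequalities give

$$E(\alpha',h')-E(\alpha,h)=M(\omega)(\alpha'-\alpha)+\omega(h'-h)+o\big(|\alpha'-\alpha|+\|h'-h\|\big) \tag{4.1}$$

as both parameters tend to $(\alpha_0,h_0)$. Setting $h=h'=h_0$ gives (1.3) and (2.1). Continuity of $E'$ on the irrationals follows from (1.3). ∎

**Proof of Theorem 1.2.** Keep $h=h_0$ fixed, and let $\Delta(\delta)=[E(\alpha_0+\delta)-E_0]/\delta$. Proposition 3.2 with $\alpha_n=\alpha_0$ and constant $\omega_n$ shows that

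$$\limsup_{\delta\downarrow0}\Delta(\delta)\le M(\omega)$$

for every eigenstate $\omega$ for $E_0$.

Next, choose $\delta_n\downarrow0$ along which $\Delta$ tends to its lower limit. After passing to a subsequence, we have eigenstates for $E(\alpha_0+\delta_n)$ that converge to some $\tilde\omega$. Proposition 3.2 with $\alpha_n=\alpha_0+\delta_n$ and $\alpha'_n=\alpha_0$ gives

$$\liminf_{\delta\downarrow0}\Delta(\delta)\ge M(\tilde\omega).$$

So the right derivative exists and equals $\min_\omega M(\omega)$. In the same way, the left derivative equals $\max_\omega M(\omega)$. ∎

**Proof of Theorem 1.3.** Uniqueness is Lemma 3.4, and continuity of $\bar a$ follows by compactness. To prove (1.5), we may assume that $a=a^*$. Subtracting $\bar a(H)$, we may also assume that $\bar a=0$.

Work in a faithful representation, and let $P_I$ be the spectral projections of $H$. Given $\varepsilon>0$, there is an $r>0$ such that $\|P_IaP_I\|\le\varepsilon$ for all intervals $I$ of length at most $2r$. Otherwise a limit of vector states would be an eigenstate with $|\omega(a)|\ge\varepsilon$.

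Cover the spectrum by finitely many consecutive disjoint intervals $I_k$ of length $r$. The sum of the blocks $P_{I_k}aP_{I_l}$ with $|k-l|\le1$ has norm at most $3\varepsilon$. Each remaining block connects separated parts of the spectrum, so it has the form $[H,B]$ with $B$ bounded. Its time average is therefore $O(1/T)$. This proves (1.5). ∎

## 5. Bloch waves

Here we prove Lemma 3.3. Throughout, $\alpha$ is irrational, $E$ is a lower edge for $H=U+U^*+V$, and all eigenstates are for $E$.

### 5.1. Invariant measures

To an eigenstate $\omega$ we associate a positive $2\times2$ matrix measure $\rho$ on $\mathbb T$, defined by

$$\int f\,d\rho_{kl}=\langle U^{-l}\Omega,\,fU^{-k}\Omega\rangle,\qquad k,l\in\{0,1\}.$$

Put $\mu=\operatorname{tr}\rho$. The equation $K\Omega=0$ says that $(U\Omega,\Omega)^{\mathsf T}=A\,(\Omega,U^{-1}\Omega)^{\mathsf T}$. By iteration, every $U^j\Omega$ is a combination of $\Omega$ and $U^{-1}\Omega$ with coefficients in $C(\mathbb T)$. So $\rho$ determines $\omega$. The same equation gives

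$$\int f(x+\alpha)\,A(x)\,d\rho(x)\,A(x)^{\mathsf T}=\int f\,d\rho . \tag{5.1}$$

Since $\det A=1$, the measure $\operatorname{Im}\rho_{01}$ is rotation invariant, hence a multiple of Lebesgue measure. Its total mass is $\operatorname{Im}\omega(U)=-\frac12\omega(v_1)=0$. Thus $\rho$ is real.

The density $P$ of the absolutely continuous part of $\rho$ satisfies

$$P(x+\alpha)=A(x)P(x)A(x)^{\mathsf T}\quad\text{a.e.} \tag{5.2}$$

By a *Bloch wave* we mean a nonzero function $u\in L^2_{\rm loc}(\mathbb R,\mathbb R^2)$ such that

$$u(x+\alpha)=sA(x)u(x),\qquad u(x+1)=s'u(x), \tag{5.3}$$

with constant signs $s,s'$. By ergodicity, $u\neq0$ almost everywhere.

**Lemma 5.1.** *If $P\ne0$, then either $P=uu^{\mathsf T}$ for a Bloch wave $u$, or $P=uu^{\mathsf T}+\tilde u\tilde u^{\mathsf T}$ for two Bloch waves such that $\det(u,\tilde u)$ is a nonzero constant.*

**Proof.** For energies $z\in(E-2g,E)$, the skew product (1.2) is uniformly hyperbolic [6]. Its stable and unstable lines are continuous in $(z,x)$ and never coincide. They rotate monotonically, and in opposite directions, as $z$ increases; this is the Herglotz property of the two Weyl functions. So for each $x$ the stable line turns by at most $\pi$ in total.

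Choose a unit vector $e_z(x)$ spanning the stable line, continuous on $(E-2g,E)\times\mathbb R$. It converges pointwise to a Borel function $e(x)$ as $z\uparrow E$. By connectedness and passage to the limit, there are constant signs $s,s'$ and a function $c>0$ with

$$A(x)e(x)=s\,c(x)e(x+\alpha),\qquad e(x+1)=s'e(x).$$

Let $n(x)$ be $e(x)$ rotated by a right angle. Then $A(x)^{\mathsf T}n(x+\alpha)=s\,c(x)^{-1}n(x)$. By (5.2), the function $\kappa=n^{\mathsf T}Pn$ satisfies $\kappa(x+\alpha)=c(x)^{-2}\kappa(x)$. So either $\kappa>0$ a.e. or $\kappa=0$ a.e. Put $u=\kappa^{-1/2}Pn$ in the first case, and $u=0$ in the second. Then $u$ satisfies (5.3).

The matrix $P-uu^{\mathsf T}$ is nonnegative and annihilates $n$. So it equals $r^2ee^{\mathsf T}$ with $r\ge0$. By (5.2) we have $r(x+\alpha)=c(x)r(x)$, and hence $\tilde u=re$ satisfies (5.3) as well. Both $u$ and $\tilde u$ are locally square integrable, since $P\in L^1$.

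Finally, $\det(u,\tilde u)$ is invariant under translation by $1$ and by $\alpha$, so it is constant. Its modulus is $r\kappa^{1/2}$, which is nonzero if both waves are nonzero. ∎

### 5.2. Absolutely continuous eigenstates

**Lemma 5.2.** *If $\mu$ is absolutely continuous, then $D_2(\omega)=0$.*

**Proof.** Consider a Bloch wave $u$ whose first component $\psi$ has norm one in $L^2(0,1)$. Represent $\mathcal A_\alpha$ on the locally square integrable functions with $f(x+1)=s'f(x)$, by setting

$$Uf=s\,f(\cdot+\alpha),\qquad Zf=e^{2\pi ix}f .$$

By (5.3), we have $K\psi=0$, and the vector state of $\psi$ has the matrix measure $uu^{\mathsf T}dx$. By Lemma 5.1, $\omega$ is a convex combination of such states. Since $D_2$ is affine, we may assume that $\omega$ is the state of $\psi$.

Let

$$H_\varepsilon=U+U^*+V(\cdot+\varepsilon/2\pi)=H+\varepsilon a+\varepsilon^2b+O(\varepsilon^3),$$

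where $a=v_2$ and $b=\frac12\partial_2^2H$. The translate $\psi_\varepsilon=\psi(\cdot+\varepsilon/2\pi)$ satisfies $H_\varepsilon\psi_\varepsilon=E\psi_\varepsilon$, and it converges to $\psi$ in norm. Put $\chi_\varepsilon=(\psi-\psi_\varepsilon)/\varepsilon$. Then

$$K\chi_\varepsilon=a\psi_\varepsilon+\varepsilon b\psi_\varepsilon+O(\varepsilon^2).$$

Pairing this with $\psi$ and using $\omega(a)=0$, we obtain

$$K\chi_\varepsilon\to a\psi,\qquad\langle a\psi,\chi_\varepsilon\rangle\to\omega(b)\qquad(\varepsilon\to0). \tag{5.4}$$

In addition,

$$\langle\chi_\varepsilon,K\chi_\varepsilon\rangle=\varepsilon^{-2}\langle\psi_\varepsilon,K\psi_\varepsilon\rangle=\varepsilon^{-2}\omega(H_{-\varepsilon}-E)=O(1).$$

So $|K|^{1/2}\chi_\varepsilon$ is bounded, by (3.1).

Write $a\psi=|K|^{1/2}\xi$ as in Lemma 3.1. Then

$$\langle a\psi,\chi_\varepsilon\rangle-\langle R_\eta a\psi,K\chi_\varepsilon\rangle=\langle\eta R_\eta\xi,|K|^{1/2}\chi_\varepsilon\rangle .$$

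Letting $\varepsilon\to0$ and using (5.4) gives $D_2^\eta(\omega)\le C\|\eta R_\eta\xi\|$. This tends to zero with $\eta$, because $\xi\perp\ker K$. ∎

### 5.3. Positive Drude weight

**Lemma 5.3.** *If $D_1(\omega)>0$ for some eigenstate $\omega$, then there is a Bloch wave $u$ with $|u|^{-2}\in L^1(\mathbb T)$.*

**Proof.** For real $f\in C(\mathbb T)$, the substitution $U\mapsto e^{i\varepsilon f}U$, $Z\mapsto Z$ defines an automorphism of $\mathcal A_\alpha$. So Lemma 3.1 applies with

$$a_f=i(fU-U^*f),\qquad b_f=-\tfrac12(f^2U+U^*f^2).$$

It follows that

$$Q(f)=\omega(b_f)-\lim_{\eta\downarrow0}\omega(a_fR_\eta a_f)$$

is a nonnegative quadratic form, and $Q(1)=D_1(\omega)$. By (3.1),

$$Q(f)\le\omega(b_f)+g^{-1}\|a_f\Omega\|^2\le C\int f^2d\mu. \tag{5.5}$$

If $f=\chi(\cdot+\alpha)-\chi$ with $\chi$ real and continuous, then $a_f=i[K,\chi]$ and $b_f=-\frac12[[K,\chi],\chi]$. Both terms in $Q(f)$ are then equal to $\langle\chi\Omega,K\chi\Omega\rangle$, so $Q(f)=0$. Such functions $f$ are uniformly dense among those of mean zero, and the seminorm $\sqrt Q$ is continuous by (5.5). Therefore

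$$D_1(\omega)\Big(\int f\,dx\Big)^2=Q(f)\le C\int f^2d\mu .$$

By the Riesz theorem, $dx=\gamma\,d\mu$ with $\gamma\in L^2(\mu)$. Lebesgue almost everywhere we have $\gamma=1/\operatorname{tr}P$. Hence

$$\int(\operatorname{tr}P)^{-1}dx=\int\gamma^2d\mu<\infty .$$

Now apply Lemma 5.1. In the first case, $|u|^2=\operatorname{tr}P$. In the second case, $|u|^{-1}\le C|\tilde u|$. ∎

### 5.4. Excluding singular eigenstates

**Lemma 5.4.** *Suppose there is a Bloch wave $u$ such that $p=|u|^2$ satisfies $1/p\in L^1(\mathbb T)$. Then $\mu$ is absolutely continuous for every eigenstate.*

**Proof.** The operators $K_y=H_{\alpha,y}-E$ on $\ell^2(\mathbb Z)$ satisfy (3.1). Let $\psi$ be a real solution of $K_y\psi=0$, let $\chi$ be a finitely supported real sequence, and put $f_j=\chi_j-\chi_{j-1}$. Then

$$\big(K_y(\chi\psi)\big)_j=f_{j+1}\psi_{j+1}-f_j\psi_{j-1},\qquad\langle\chi\psi,K_y(\chi\psi)\rangle=-\sum_jf_j^2\psi_j\psi_{j-1}. \tag{5.6}$$

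So both $|\langle\chi\psi,K_y(\chi\psi)\rangle|$ and $\|K_y(\chi\psi)\|^2$ are bounded by $2\sum f_j^2|\vec\psi_j|^2$.

*Step 1: a weighted inequality.* For almost every $y$, the vectors $\vec u_j=s^ju(y+j\alpha)$ form a nonzero solution of (1.2). Put $p_j=p(y+j\alpha)$. By the ergodic theorem we may assume that $\sum_{j>0}1/p_j=\infty$.

Let $\phi$ be a real sequence supported in $|j|<q$, and put $\mathcal E=\langle\phi,|K_y|\phi\rangle$. Decompose

$$\vec\phi_j=z_j\vec u_j+r_j,\qquad r_j\perp\vec u_j .$$

With $w_j=\det(\vec u_j,\vec\phi_j)$, we have $|r_j|^2=w_j^2/p_j$.

By (5.6), $\langle\phi,K_y(\chi u)\rangle=\sum f_jw_j$. The Cauchy–Schwarz inequality for $|K_y|$, together with (3.1) and (5.6), gives

$$\Big(\sum f_jw_j\Big)^2\le C\mathcal E\sum p_jf_j^2$$

for every finitely supported $f$ with sum zero. The condition on the sum can be dropped. Indeed, we may cancel the sum by adding a multiple of $1/p_j$ on a long interval to the right of all supports. This adds arbitrarily little to $\sum p_jf_j^2$, because $\sum 1/p_j=\infty$. Taking $f=w/p$ now yields $\sum|r_j|^2\le C\mathcal E$.

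Next,

$$(z_{j+1}-z_j)\vec u_{j+1}=A(y+j\alpha)r_j-r_{j+1}+\big((K_y\phi)_j,0\big)^{\mathsf T}.$$

Since $\|K_y\phi\|^2\le C\mathcal E$, it follows that $\sum p_{j+1}(z_{j+1}-z_j)^2\le C\mathcal E$. As $z_{-q}=0$, this gives $z_j^2\le C\mathcal E\sum_{|l|\le q}1/p_l$. So for every set $I$ of integers in $[-q,q]$,

$$\sum_{j\in I}|\vec\phi_j|^2\le C\mathcal E\Big(1+\sum_{|l|\le q}\frac1{p_l}\,\sum_{j\in I}p_j\Big). \tag{5.7}$$

The constant depends only on $V$, $E$ and $g$.

*Step 2: trial functions.* Let $\omega$ be any eigenstate. Write

$$d\rho=(y_1y_1^{\mathsf T}+y_2y_2^{\mathsf T})\,d\mu$$

with real Borel vector functions $y_1,y_2$. For each $x\in\mathbb T$ and $i\in\{1,2\}$, let $\psi$ be the solution of $K_x\psi=0$ with $\vec\psi_0=y_i(x)$. Denote by $\mathbb E$ the sum over $i$ of the integral against $d\mu(x)$. By (5.1),

$$\mathbb E\big[f(x+j\alpha)\,\vec\psi_j\vec\psi_j^{\,\mathsf T}\big]=\int f\,d\rho\qquad\text{for all }j\in\mathbb Z. \tag{5.8}$$

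Let $\chi_j=\max(1-|j|/q,0)$ and $\phi=\chi\psi$. By (5.6) and (5.8), both $\mathbb E\langle\phi,K_x\phi\rangle$ and $\mathbb E\|K_x\phi\|^2$ are $O(1/q)$.

For $0\le t\le1/q$, we have $\mathbb E\|(K_{x+t}-K_x)\phi\|^2=O(qt^2)$. Since $\omega(V')=2\pi\omega(v_2)=0$, we also have

$$\mathbb E\langle\phi,(K_{x+t}-K_x)\phi\rangle=\omega\big(V(\cdot+t)-V\big)\sum_j\chi_j^2=O(qt^2).$$

By (3.1), the quantity $\mathcal E_t=\langle\phi,|K_{x+t}|\phi\rangle$ therefore satisfies

$$\mathbb E\,\mathcal E_t\le C/q,\qquad0\le t\le1/q. \tag{5.9}$$

*Step 3: choosing the scale.* Let $q$ be a large continued fraction denominator of $\alpha$. Then $j\alpha$ is at distance more than $1/(2q)$ from the integers for $0<|j|<q$. So for every $x$, the arcs $x+j\alpha+[0,1/q]$ with $|j|\le q$ cover each point at most six times.

Let $S\subset\mathbb T$ be compact, and put $S_q=S+[0,1/q]$. The averages over $t\in[0,1/q]$ of

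$$F_1=\sum_{|j|\le q}p^{-1}(x+t+j\alpha),\qquad F_2=\sum_{|j|\le q}(p\,1_{S_q})(x+t+j\alpha)$$

are at most $6q\int p^{-1}$ and $6q\int_{S_q}p$, respectively. Let $\bar{\mathcal E}$ be the average of $\mathcal E_t$ over the same interval.

For each $x$ and $i$, we can choose $t$ such that Step 1 applies to $y=x+t$, and such that each of $\mathcal E_t$, $F_1$, $F_2$ is at most four times its average. Then (5.7) gives

$$\sum_{|j|\le q}1_S(x+j\alpha)|\vec\phi_j|^2\le C\bar{\mathcal E}\Big(1+q^2\int_{S_q}p\Big).$$

This inequality no longer involves the chosen $t$, so we can apply $\mathbb E$ to it. For $|j|\le q/4$ we have $|\vec\phi_j|\ge\frac12|\vec\psi_j|$. Using (5.8) and (5.9), we conclude that

$$\mu(S)\le C\Big(q^{-2}+\int_{S_q}p\Big).$$

Letting $q\to\infty$ yields $\mu(S)\le C\int_Sp$ for every compact $S$. ∎

Lemma 3.3 follows. If $D_1>0$ for one eigenstate, then Lemmas 5.3 and 5.4 show that all eigenstates have absolutely continuous $\mu$. By Lemma 5.2, they all have $D_2=0$.

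## 6. Uniqueness of eigenstates

It remains to prove Lemma 3.4. Here $H=U+U^*+\lambda(Z+Z^*)$. The automorphism $Z\mapsto-Z$ changes the sign of $\lambda$. The automorphism

$$W_{(m,n)}\mapsto W_{(-n,m)} \tag{6.1}$$

maps $H$ to $\lambda$ times the Hamiltonian with coupling $1/\lambda$. So we may assume that $0<\lambda\le1$.

We use the following theorem, due to Delyon [8] for $\lambda<1$ and to Jitomirskaya [18] for $\lambda=1$.

*If $0<\lambda\le1$ and $\alpha$ is irrational, then the AM operator $H_{\alpha,x}$ has no eigenvalue on $\ell^2(\mathbb Z)$, for any $x$.*

### 6.1. The linear equations

Fix $E\in\Sigma_\alpha$, and put $K=H-E$. Let $\mathcal L$ be the space of linear functionals $\phi$ on the polynomials in the $W_m$ such that $\phi(Ka)=\phi(aK)=0$ for all $a$. Every eigenstate belongs to $\mathcal L$.

Write $\phi_{m,n}=\phi(W_{(m,n)})$, $c_n=\cos(\pi\alpha n)$ and $s_n=\sin(\pi\alpha n)$. Note that $c_n\ne0$ for all $n$, and $s_n\neq0$ for $n\ne0$. By (1.4), $\phi\in\mathcal L$ if and only if

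$$c_n(\phi_{m+1,n}+\phi_{m-1,n})+\lambda c_m(\phi_{m,n+1}+\phi_{m,n-1})=E\phi_{m,n}, \tag{6.2}$$

$$s_n(\phi_{m+1,n}-\phi_{m-1,n})=\lambda s_m(\phi_{m,n+1}-\phi_{m,n-1}). \tag{6.3}$$

A solution is determined by its values on two adjacent columns, or on two adjacent rows. The system is invariant under $m\mapsto-m$ and under $n\mapsto-n$.

If $\phi$ is odd in $m$, then $\phi_{0,n}=0$, and (6.3) with $m=0$ gives $\phi_{1,n}=0$ for $n\neq0$. So these solutions form a space of dimension at most one. The same holds for the solutions that are odd in $n$.

Now let $\phi$ be even in both variables. Put $a_n=\phi_{0,n}$, $b_n=\phi_{1,n}$ and $\beta_n=s_nb_n$. Using (6.2) at $m=0$, and eliminating $\phi_{2,n}$ from the two equations at $m=1$, we find

$$\lambda(a_{n+1}+a_{n-1})=Ea_n-2c_nb_n,\qquad\lambda(\beta_{n+1}+\beta_{n-1})=E\beta_n-2s_nc_na_n. \tag{6.4}$$

So $\phi$ is determined by $a_0$, $a_1$ and $b_1$.

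For general $\phi\in\mathcal L$, let $\theta(\phi)$ be the average of the four values $\phi_{\pm1,\pm1}$. We have shown that

$$\mathcal L_0=\{\phi\in\mathcal L:\ \phi_{0,0}=\theta(\phi)=0\}$$

has dimension at most three.

To describe $\mathcal L_0$, consider formal series in the $W_{(m,n)}$ in which $m$ is bounded above, and only finitely many $n$ occur for each $m$. They form an algebra. The coefficient $\tau$ of $W_0$ is a trace on it. We have

$$K=(1+N)U,\qquad N=(\lambda Z+\lambda Z^*-E)U^{-1}+U^{-2},$$

so $K$ has the two-sided inverse $U^{-1}\sum_{k\ge0}(-N)^k$.

The functional $G(a)=\tau(K^{-1}a)$ satisfies $G(Ka)=G(aK)=\tau(a)$. Its values $G_{m,n}$ vanish outside the cone $m>|n|$, and $G_{1,0}=1$. Away from the origin it solves (6.2). Taking $m=n$ in that equation gives $G_{n+1,n}=(-\lambda)^n$ for $n\geq0$.

The same construction in the four axis directions gives functionals $G^e$, for $e=\pm e_1,\pm e_2$. They are supported in four disjoint cones, none of which meets the diagonals $|m|=|n|$. For $n\ge0$,

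$$G^{\pm e_1}_{\pm(n+1),\,n}=(-\lambda)^n,\qquad G^{\pm e_2}_{n,\,\pm(n+1)}=\lambda^{-1}(-\lambda)^{-n}. \tag{6.5}$$

Their differences span a three-dimensional subspace of $\mathcal L_0$. Therefore

$$\mathcal L_0=\Big\{\sum_et_eG^e:\ \sum_et_e=0\Big\}. \tag{6.6}$$

### 6.2. A conserved Wronskian

**Lemma 6.1.** *The difference of any two eigenstates for $E$ belongs to $\mathcal L_0$.*

**Proof.** Let $\omega$ be an eigenstate, and let $\Pi_x$ be the projection onto the eigenspace of $Z$ for the eigenvalue $e^{2\pi ix}$ in its GNS space. The sequence $j\mapsto\Pi_xU^j\Omega$ is a vector-valued solution of $H_{\alpha,x}\psi=E\psi$. It is square summable, since $\|\Pi_xU^j\Omega\|=\|\Pi_{x+j\alpha}\Omega\|$. By the theorem quoted above, it vanishes.

So the spectral measure of $Z$ for $\Omega$ has no atoms. By Wiener's theorem, for each fixed $m$ the Cesàro means of $|\omega(W_{(m,n)})|^2$ tend to zero as $n\to\pm\infty$.

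Now let $\omega$ and $\omega'$ be two eigenstates. Define $a_n,\beta_n$ and $a'_n,\beta'_n$ from their parts that are even in both variables. By (6.4), the quantity

$$w_n=a_{n+1}\beta'_n-a_n\beta'_{n+1}+\beta_{n+1}a'_n-\beta_na'_{n+1}$$

is independent of $n$. Its Cesàro means tend to zero, so $w_0=0$. Since $a_0=a'_0=1$ and $\beta_0=\beta_0'=0$, we have $w_0=s_1\big(\theta(\omega)-\theta(\omega')\big)$. Hence $\theta(\omega)=\theta(\omega')$. ∎

### 6.3. Conclusion

Let $\omega,\omega'$ be eigenstates for $E$. By Lemma 6.1 and (6.6),

$$\phi=\omega-\omega'=\sum_e t_eG^e,\qquad \sum_e t_e=0 .$$

Assume first that $\lambda<1$ and that $E$ is a lower edge. Since $|\phi_{m,n}|\le2$, equation (6.5) forces $t_{\pm e_2}=0$. Then $\phi(U)=t_{e_1}=-\phi(U^*)$. On the other hand $\phi(v_1)=0$ by Lemma 3.1, that is, $\phi(U)=\phi(U^*)$. So $\phi=0$.

Now let $\lambda=1$, and let $E\in\Sigma_\alpha$ be arbitrary. Put $Y=W_{(1,1)}$. Since every $G^e$ vanishes on the diagonal, all eigenstates for $E$ agree on the powers of $Y$.

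Let $\Pi$ be the projection onto the eigenspace of $Y$ for the eigenvalue $-e^{i\pi\alpha}$. We claim that $\Pi\Omega=0$ for every eigenstate.

We have $UY=e^{2\pi i\alpha}YU$ and

$$H=U^*(1+e^{i\pi\alpha}Y)+(1+e^{-i\pi\alpha}Y^*)U .$$

Consider the representation on $\ell^2(\mathbb Z)$ in which $(U\psi)_j=\psi_{j+1}$ and $(Y\psi)_j=-e^{i\pi\alpha(2j-1)}\psi_j$. In this representation,

$$(H\psi)_j=\gamma_{j-1}\psi_{j-1}+\bar\gamma_j\psi_{j+1},\qquad\gamma_j=1-e^{2\pi i\alpha j}.$$

Since $\gamma_0=0$, this operator is a direct sum of its restrictions to $j\ge1$ and $j\le0$. The two restrictions are unitarily equivalent, because $|\gamma_{-j}|=|\gamma_j|$.

Suppose that $\Pi\Omega\neq0$. The vectors $U^{1-j}\Pi\Omega$ are mutually orthogonal eigenvectors of $Y$, with eigenvalues $-e^{i\pi\alpha(2j-1)}$. So $\psi_j=\langle U^{1-j}\Pi\Omega,\Omega\rangle$ is an $\ell^2$ solution of $H\psi=E\psi$ in the above representation, with $\psi_1\neq0$. Hence $E$ has a normalized eigenvector supported in $j\ge1$, and another one supported in $j\le0$.

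These define two eigenstates whose spectral measures for $Y$ are mutually singular. This contradicts the fact that all eigenstates agree on the powers of $Y$, and the claim is proved.

Finally, $W_{(n+1,n)}=e^{-i\pi\alpha n}UY^n$. So (6.5) gives

$$\phi(U)=t_{e_1}=\phi\big(U(-e^{-i\pi\alpha}Y)^n\big),\qquad n\ge0 .$$

Average over $n$. By the mean ergodic theorem and the claim, $\phi(U)=0$.

This holds for the difference of any two eigenstates. Since the automorphism (6.1) preserves $H$ when $\lambda=1$, we also get $\phi(Z)=\phi(U^*)=\phi(Z^*)=0$. So all four coefficients $t_e$ vanish, and $\omega=\omega'$. This proves Lemma 3.4, and with it Theorems 1.1, 1.2, and 1.3. ∎
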